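\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\py}{\mathbf P}
\newcommand{\ey}{\mathbf E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{A Demixing Hard Sphere Mixture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider hard spheres of two colours in $\R^d$, with exclusion distance
$1$ between different colours and $\sigma<1$ between equal colours.
Carmesin, Frisch and Percus \cite{cfp} predicted that in high dimension
the colours separate once the density is large enough. We prove this
whenever $\sigma^d$ tends to a limit less than $1$, and we find the
limiting threshold. In particular, the critical activity of the
Widom--Rowlinson model is asymptotic to $e$ divided by the volume of the
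unit ball.
\end{abstract}

\section{Introduction}

A {\bf particle} is a pair $(x,i)\in\R^d\times\{+1,-1\}$, with {\bf
centre} $x$ and {\bf colour} $i$. Fix $\sigma\in[0,1)$. Two particles
{\bf conflict} if they have different colours and their centres are at
distance less than $1$, or if they have the same colour and their
centres are at distance less than $\sigma$.

Let $\mu$ be Lebesgue measure, scaled so that the unit ball has measure
$1$. The {\bf hard sphere mixture} with {\bf activity} $\zeta$ in a
bounded set $\Lambda$ is a Poisson process in $\Lambda$, of intensity
$\zeta\mu$ for each colour, conditioned to have no conflicts. We write
$\py_\Lambda$ for its law. A {\bf Gibbs measure} is the law of a
conflict-free configuration $X$ in $\R^d$ with the following property.
For each bounded $\Lambda$, given the particles outside $\Lambda$, those
inside form such a Poisson process conditioned on $X$ having no
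conflicts. The case $\sigma=0$ is the {\bf Widom--Rowlinson model}
\cite{wr}. For $\sigma>0$ the model is the symmetric mixture with {\bf
non-additivity} $1/\sigma-1$.

Under a (translation-){\bf invariant} Gibbs measure, the {\bf density}
of a colour is the expected number of its centres in a unit ball. The
{\bf magnetization} is the density of $+1$ minus the density of $-1$.
Let $M_d(\zeta)$ be the supremum of the magnetization over all invariant
Gibbs measures. The mixture {\bf demixes} if $M_d(\zeta)>0$. Reversing
the colours then shows that the Gibbs measure is not unique. Put
$$\zeta_*(s)=\frac1{1-s}\,\exp\Big(\frac{1+s}{1-s}\Big).$$

\begin{thm}\label{main}
Let $\sigma=\sigma(d)$ satisfy $\sigma^d\to s_\infty\in[0,1)$ as
$d\to\infty$, and fix $\zeta>0$.
\begin{enumerate}
\item[(i)] If $\zeta>\zeta_*(s_\infty)$ then
$\liminf_{d\to\infty}M_d(\zeta)>0$.
\item[(ii)] If $\zeta<\zeta_*(s_\infty)$ then
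$\lim_{d\to\infty}M_d(\zeta)=0$.
\end{enumerate}
\end{thm}

Thus, for any $A>0$, a non-additivity of $A/d$ produces demixing in all
large dimensions. Define the {\bf critical activity} $\zeta_c(d)$ to be
the infimum of the activities at which there is more than one Gibbs
measure.

\begin{thm}\label{wrthm}
If $\sigma^d\to0$ then $\zeta_c(d)\to e$. This applies to the
Widom--Rowlinson model, and to every fixed $\sigma<1$.
\end{thm}

Ruelle \cite{ruelle} proved that the Widom--Rowlinson model demixes at
large activity, and his argument allows a core $\sigma<\sqrt3/2$.
Lebowitz and Lieb \cite{ll} treated soft repulsions. Proofs by
percolation were given by Chayes, Chayes and Koteck\'y \cite{cck} and by
Georgii and H\"aggstr\"om \cite{gh}. To our knowledge, all earlier
upper bounds on $\zeta_c(d)$ grow at least exponentially with $d$, and
none of the earlier proofs covers $\sigma$ close to $1$. The lower bound
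$\zeta_c\geq e/(1+\sigma^d)$ follows from a theorem of Michelen and
Perkins \cite{mp}.

The constant $e$ is the mean-field value of \cite{wr}. More generally,
$\zeta_*$ is the threshold given by the second virial approximation, on
which the prediction of \cite{cfp} rests. Santos and L\'opez de Haro
\cite{sl} develop that approximation further, and note the lack of a
general proof of demixing for positive non-additivity. For the related
hard-core gas on $\Z^d$, Hadas and Peled \cite{hp} locate the transition
to within a factor of order $\log d$. They use reflection positivity,
which is not available here.

Our theorems concern a fixed activity as $d\to\infty$. Unlike
\cite{ruelle}, they do not give demixing at all large activities in one
given dimension. Also, when $s_\infty>0$, part (ii) does not assert that
the magnetization is exactly zero.

The plan of the proof of part (i) comes from the percolating hard sphere
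construction of Cotar, Holroyd and Revelle \cite{chr}; see \cite{penrose}
for an earlier planar comparison in high dimension. They attach to each
vertex of a planar lattice a cell that is large in the other $d-2$
directions. High dimension makes each cell likely to succeed, planar
percolation links the successful cells, and a random translation followed
by a limit gives an invariant process. We use the cubes
$$W(v)=\big(\ell v+[-\ell,\ell]^2\big)\times[-\ell,\ell]^{d-2},
\qquad v\in\Z^2,\quad \ell=d^2,$$
as {\bf cells}. We shall define {\bf good} cells in such a way that each
has a dominant colour, and adjacent good cells have the same one. Write
$D^{(r)}$ for the set of points at distance at most $r$ from $D$.

\begin{thm}\label{cells}
Let $\zeta>\zeta_*(s_\infty)$ and let $d$ be large. Let $T\subset\Z^2$ be
finite, and let $\Lambda$ be a bounded set containing $W(v)^{(d+2)}$ for
all $v\in T$. Then
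$$\py_\Lambda\big(W(v)\text{ is good for no }v\in T\big)\leq e^{-d|T|/9}.$$
\end{thm}

The independence used in \cite{chr} is absent here, and three
ingredients replace it. First, two unit balls in high dimension typically
have a tiny overlap, and this forces the configuration to obey mean-field
equations with a small error. Second, the equations still hold after all
large clusters are given colour $+1$, and this rules out interfaces
between the colours. Third, a variance identity rules out the symmetric
solution when $\zeta>\zeta_*$.

Section \ref{construction} defines good cells, and Section \ref{proof}
proves Theorem \ref{cells}. Section \ref{stat} derives Theorems
\ref{main}(i) and \ref{wrthm} from it. Theorem \ref{main}(ii) is proved
in Section \ref{low}.

\section{Construction}\label{construction}

Throughout, $d$ is large and $s=\sigma^d$. Positive constants $C,c$
depend only on $\zeta$ and $s_\infty$, and $o(1)$ refers to
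$d\to\infty$. All integrals over $\R^d$ are with respect to $\mu$, and
$(f,g)=\int fg$. We put
$$\eps=e^{-\sqrt d},\qquad N_0=\mu(W(0))\geq d^{2d}.$$
Since $\ell=d^2$, every cell $W$ satisfies
\begin{equation}\label{growth}
\mu(W^{(r)})\leq(1+r/\ell)^dN_0\leq e^{r/d}N_0 .
\end{equation}

\subsection*{Fields}

Let $B(x,r)$ be the open Euclidean ball, and define the operators
$$Kf(x)=\int_{B(x,1)}f,\quad K_\sigma f(x)=\int_{B(x,\sigma)}f,\quad
P=\frac{K+K_\sigma}2,\quad Q=\frac{K-K_\sigma}2 .$$
Their kernels are symmetric, non-negative, and at most $\ind[|x-y|<1]$.
The kernels of $P$ and $Q$ have total masses $p=(1+s)/2$ and $q=(1-s)/2$.

Given a configuration $X$, let $n_i(x)$ be the number of its particles
that conflict with $(x,i)$. Put
$$\lambda_i=\zeta\ind[n_i=0],\qquad \lambda=\lambda_++\lambda_-,\qquad
h=\lambda_+-\lambda_- .$$
Every Gibbs measure satisfies the Georgii--Nguyen--Zessin equation (see
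\cite{der}):
\begin{equation}\label{gnz}
\ey\sum_{\xi\in X}f(\xi,X\setminus\{\xi\})
=\ey\sum_i\int f\big((x,i),X\big)\lambda_i(x)\,\mu(dx).
\end{equation}
So does $\py_\Lambda$, provided $f$ vanishes for centres outside
$\Lambda$. In particular, the magnetization of an invariant Gibbs measure
is $\ey h(0)$.

Next define
$$\alpha=P\lambda,\quad\beta=Qh,\quad
b_i=\alpha-i\beta=K_\sigma\lambda_i+K\lambda_{-i},\quad
m_i=\zeta e^{-b_i}.$$
If $n_i$ were Poisson with mean $b_i$, then $m_i$ would be the mean of
$\lambda_i$. Finally, put
\begin{equation}\label{fields}
\rho=m_++m_-=2\zeta e^{-\alpha}\cosh\beta,\qquad
u=m_+-m_-=\rho\tanh\beta .
\end{equation}
We always have $0\leq b_i\leq2\zeta$, so that $c\leq\rho\leq2\zeta$ and
$|\beta|\leq C|u|$.

\subsection*{Good cells}

Let $\rho_0=\rho_0(\zeta)$ be the solution of
$\rho_0e^{p\rho_0}=2\zeta$. Then $q\rho_0>1$ if and only if
$\zeta>\zeta_*(s)$. When $\zeta>\zeta_*(s_\infty)$ we may therefore fix
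$\gamma>0$ such that, for all large $d$,
\begin{equation}\label{gamma}
q\rho_0^2-\rho_0\geq3\gamma .
\end{equation}
A cell $W$, or any translate of one, is {\bf good with colour}
$\tau\in\{+1,-1\}$ if
$$\mu\{x\in W:\tau u(x)>0\}\geq\tfrac9{10}N_0
\qquad\text{and}\qquad \tau\int_Wh\geq\frac\gamma\zeta N_0 .$$
This event depends only on the particles in $W^{(2)}$. Adjacent cells
share half of their volume, so adjacent good cells have the same colour.

\section{Proof of Construction}\label{proof}

We prove Theorem \ref{cells} after a series of lemmas. The assumption
$\zeta>\zeta_*(s_\infty)$ is not needed until the subsection on
stability.

\subsection*{Volume bounds}

Let $S_r$ be the operator that averages over spheres of radius $r$. Let
$J$ be convolution with the centred Gaussian law whose coordinates are
independent with variance $1/(2d)$.

\begin{lemma}\label{gauss}
In operator norm on $L^2$, the operators $K$ and $S_1$ are within $o(1)$
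of $J^2$, and $K_\sigma$ and $sS_\sigma$ are within $o(1)$ of $sJ^2$. In
particular, $(f,Pf)$ and $(f,Qf)$ are at least $-o(1)\|f\|_2^2$.
\end{lemma}

\begin{lemma}\label{net}
Let $D$ be a bounded Borel set with $N:=\mu(D^{(2)})\geq2^d$. There is a
set $\mathcal F$ of functions $D^{(1)}\to[0,1]$, with
$\log|\mathcal F|\leq\eps^{10}N$, that has the following property. For
each $A\in\{K,K_\sigma,P,Q\}$ and each measurable $\psi:\R^d\to[0,1]$,
some $\phi\in\mathcal F$ satisfies
$$\int_{D^{(1)}}|A\psi-\phi|\leq\eps N.$$
\end{lemma}

We extend the members of $\mathcal F$ by zero. For the next lemma write
$$\mathcal E_A(f;D)=\int_D\int A(x,y)\,|f(x)-f(y)|\,\mu(dy)\mu(dx).$$

\begin{lemma}\label{poin}
For every bounded measurable $f$, Borel set $D$ and cell $W$,
$$\mathcal E_K(f;D)\leq C\,\mathcal E_Q(f;D^{(1)}),\qquad
\frac1{N_0}\int_W\int_W|f(x)-f(y)|\leq32d^4\,\mathcal E_K(f;W^{(1)}).$$
\end{lemma}

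\begin{proof}[Proof of Lemma \ref{gauss}]
One coordinate of a uniform point on the sphere of radius $\sqrt d$ has
density proportional to $(1-y^2/d)^{(d-3)/2}$. By Scheff\'e's lemma this
converges in $L^1$ to the standard normal density. Hence the Fourier
multiplier of $S_r$ is $e^{-r^2|k|^2/2d}+o(1)$, uniformly in $r$ and $k$.
For $r\leq1$ it follows that $\|S_r-J^2\|\leq C(1-r)+o(1)$. Now use
$K_\sigma=\int_0^\sigma S_r\,d(r^d)$, the same formula for $K$, and the
bounds $\int_0^1(1-r)\,d(r^d)\leq1/d$ and $\sigma^d(1-\sigma)\leq1/d$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{net}]
The idea of building a net from a few eigenvalues is familiar from
mean-field approximations; see for example \cite{bm}. Let
$k(y)=\mu(B(0,1)\cap B(y,1))$. Then $k\leq1$ and $\int k=1$. The
intersection lies in a ball of radius $\sqrt{1-|y|^2/4}$, so
$k(y)\leq(15/16)^{d/2}$ when $|y|\geq1/2$. Therefore
$$\int k^2\leq\kappa:=2^{-d}+(15/16)^{d/2}.$$

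Regard $A$ as an operator from $L^2(D^{(2)})$ to $L^2(D^{(1)})$. The
kernel of $AA^*$ is at most $k(x-y)$, so the fourth powers of the
singular values of $A$ sum to at most $\kappa N$. Thus the number $j$ of
singular values exceeding $\eps/4$ is at most $256\kappa N/\eps^4$.

Each $\psi$ has norm at most $\sqrt N$. So the functions $A\psi$ lie
within $\eps\sqrt N/4$ of a $j$-dimensional ball of radius $\sqrt N$, and
they are covered by $(9/\eps)^j$ balls of radius $\eps\sqrt N/2$. Choose
one function $A\psi$ from each ball that contains one, and do this for
all four operators. The Cauchy--Schwarz inequality gives the required
approximation. The bound on $|\mathcal F|$ holds because $\kappa$ is
exponentially small in $d$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{poin}]
Let $Z$ be uniform in the shell $\max(\sigma,1/2)\leq|z|<1$. Its density
is at most $CQ(0,z)$. Let $Y$ be independent and uniform in $B(0,1)$.
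Since $|Y|\leq2|Z|$, we may write $Y=Z_1+Z_2$ with $|Z_1|=|Z_2|=|Z|$.
Choose $Z_1$ uniformly among the possibilities. By rotation invariance,
each of $Z_1,Z_2$ has the law of $Z$. The first bound now follows from
the triangle inequality along $x$, $x+Z_1$, $x+Y$.

For the second, write $\mathcal E=\mathcal E_K(f;W^{(1)})$. If
$|z|\leq1/d$, then $B(x,1)\cap B(x+z,1)$ has measure at least
$(1-1/d)^d\geq1/4$. Averaging the triangle inequality over this set gives
$\int_W|f(x+z)-f(x)|\leq8\mathcal E$. A shift of length at most $2\ell$
is a sum of $2\ell d$ such shifts, and $W$ is convex. So if $x$ is
uniform in $W$, resampling one of its coordinates changes $f(x)$ by at
most $32\ell d\,\mathcal E/N_0$ in mean absolute value. Resample the $d$
coordinates in turn.
\end{proof}

\subsection*{Random points}

Write $\Delta_\xi g=g(X\cup\{\xi\})-g(X)$. Call a function $g$ of the
configuration {\bf steady} if $|\Delta_\xi g|\leq C$ whenever $\xi$
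conflicts with no particle of $X$. Note that adding a particle changes
$\lambda_\pm$ and $n_\pm$ only on a unit ball.

For a bounded function $f(\xi,X)$ with bounded spatial support, put
\begin{equation}\label{F}
F=\sum_{\xi\in X}f(\xi,X\setminus\{\xi\})
-\sum_i\int f\big((x,i),X\big)\lambda_i(x)\,\mu(dx).
\end{equation}
Equation (\ref{gnz}) gives the integration by parts formula
\begin{equation}\label{ibp}
\ey[Fg]=\ey\sum_i\int f\big((x,i),X\big)\lambda_i(x)\,
\Delta_{(x,i)}g\;\mu(dx).
\end{equation}
There are no integrability problems below, since $X$ is stochastically
dominated by the Poisson process.

\begin{lemma}\label{conc}
Suppose that $|f|\leq1$, that $f$ vanishes for centres outside a fixed
set of measure $N$, and that $F$ is steady. Then
$\py(|F|>\eps N)\leq2e^{-c\eps^2N}$.
\end{lemma}

Let $D$, $N$ and $\mathcal F$ be as in Lemma \ref{net}. For a suitable
constant $C_1$, call a configuration {\bf regular} if
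\begin{enumerate}
\item[(R1)] it has at most $C_1N$ centres in $D^{(1)}$;
\item[(R2)] $\big|\sum_{x:(x,i)\in X}\phi(x)-\int\phi\lambda_i\big|
\leq\eps N$ for all $\phi\in\mathcal F$ and both $i$;
\item[(R3)] $\int_D|A(\lambda_i-m_i)|\leq C_1\eps N$ for $A\in\{P,Q\}$
and both $i$.
\end{enumerate}

\begin{lemma}\label{regular}
Under any Gibbs measure, and under $\py_\Lambda$ when
$\Lambda\supseteq D^{(2)}$, the configuration is regular with
probability at least $1-e^{-c\eps^2N}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{conc}]
We follow Chatterjee \cite{chat}. Let $G(\theta)=\ey e^{\theta F}$. For
$|\theta|\leq1$, formula (\ref{ibp}) with $g=e^{\theta F}$ gives
$|G'(\theta)|\leq C|\theta|NG(\theta)$. Hence
$G(\theta)\leq e^{C\theta^2N}$, and Markov's inequality finishes the
proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{regular}]
Poisson domination handles (R1). Lemma \ref{conc} and a union bound over
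$\mathcal F$ handle (R2).

For (R3) we use the Stein--Chen method \cite{chen}. For $b\geq0$ let
$G_b(n)=\int_0^1e^{-by}y^n\,dy$. Integration by parts gives
\begin{equation}\label{stein}
\ind[n=0]-e^{-b}=bG_b(n)-nG_b(n-1),
\end{equation}
where the last term is $0$ when $n=0$. Both $G_b(n)$ and $nG_b(n-1)$ lie
in $[0,1]$.

Fix $i$ and $\phi,\phi',\phi''\in\mathcal F$, and put
$b=\zeta(\phi'+\phi'')$. Take
$$f(\xi,X)=\int\ind[\xi\text{ conflicts with }(x,i)]\;\phi(x)\,
G_{b(x)}(n_i(x))\,\mu(dx).$$
Then $|f|\leq1$, $f$ is supported in $D^{(2)}$, and (\ref{F}) becomes
$$F=\int\phi\,\big[n_iG_b(n_i-1)-b_iG_b(n_i)\big].$$
The integrand is bounded. Adding a particle changes $n_i$ on a set of
measure at most $1$, and changes $b_i$ by at most $2\zeta$ in $L^1$.
Hence $F$ is steady. By Lemma \ref{conc}, with probability at least
$1-4|\mathcal F|^3e^{-c\eps^2N}$ we have $|F|\leq\eps N$ for all choices
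of $i,\phi,\phi',\phi''$.

Suppose this holds. By Lemma \ref{net} we can choose $\phi',\phi''$ with
$\int_{D^{(1)}}|b-b_i|\leq2\zeta\eps N$. Then (\ref{stein}) gives
$|\int\phi(\lambda_i-m_i)|\leq C\eps N$ for every $\phi\in\mathcal F$.
Let $\psi$ be the indicator of the subset of $D$ on which
$A(\lambda_i-m_i)$ is positive, or of the subset on which it is negative.
We have $\int\psi A(\lambda_i-m_i)=\int(A\psi)(\lambda_i-m_i)$, and
$A\psi$ is supported in $D^{(1)}$. Approximating $A\psi$ by a member of
$\mathcal F$ proves (R3).
\end{proof}

\subsection*{Recolouring}

Let $X$ have law $\py_\Lambda$, with $\Lambda\supseteq D^{(2)}$. Join two
centres if they are at distance less than $1$, and call the components
{\bf clusters}. Each cluster has a single colour. Given the centres, the
colours of the clusters are independent and uniform. This is the
random-cluster representation of \cite{cck,gh}.

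Call a cluster {\bf large} if it has at least $\eps^{-4}$ centres in
$D^{(1)}$, and {\bf small} otherwise. Let $\hat X$ be obtained from $X$
by giving every large cluster colour $+1$. Its fields are also marked
with hats. Write $f^+=\max(f,0)$, and define the bounded function
$$\mathrm{err}=\sum_{A\in\{P,Q\}}\sum_i
\Big(|A(\lambda_i-m_i)|+|A(\hat\lambda_i-\hat m_i)|\Big)
+|\alpha-\hat\alpha|+(|\beta|-\hat\beta)^+ .$$

\begin{lemma}\label{recolour}
With probability at least $1-e^{-\eps^7N}$ we have
$\int_D\mathrm{err}\leq C\eps N$.
\end{lemma}

\begin{proof}
As in the uniqueness argument of Aizenman, Kesten and Newman \cite{akn},
the point is that large clusters are few. Condition on centres that
satisfy (R1). There are at most $C_1\eps^4N$ large clusters, so the
conditional law of $\hat X$ is at most $2^{C_1\eps^4N}$ times that of
$X$. By Lemma \ref{regular}, both $X$ and $\hat X$ are therefore regular
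with probability at least $1-e^{-c\eps^2N}$.

For $\phi\in\mathcal F$, let $Y_\phi$ be the sum of $i\phi(x)$ over the
particles $(x,i)$ of small clusters. Given the centres, this is a sum of
independent signs, with weights whose squares sum to at most
$\eps^{-4}C_1N$. By Hoeffding's inequality, $|Y_\phi|\leq\eps N$ for all
$\phi\in\mathcal F$ with probability at least
$1-2|\mathcal F|e^{-c\eps^6N}$.

Suppose that all these events occur. The first terms of $\mathrm{err}$
are controlled by (R3). Let $\psi$ be the indicator of any subset of $D$,
and approximate $P\psi$ by $\phi\in\mathcal F$. Since $X$ and $\hat X$
have the same centres, (R2) gives
$$\int\psi(\alpha-\hat\alpha)=\int\phi(\lambda-\hat\lambda)+O(\eps N)
=O(\eps N).$$
This controls $|\alpha-\hat\alpha|$. Now approximate $Q\psi$ by
$\phi\in\mathcal F$ instead. For $\tau=\pm1$, (R2) gives
$$\int\psi(\hat\beta-\tau\beta)
=\sum_{(x,i)\text{ in large clusters of }X}(1-\tau i)\phi(x)
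+(1-\tau)Y_\phi+O(\eps N).$$
The sum is non-negative, so the right side is at least $-C\eps N$. Taking
$\psi$ to be the indicator of $D\cap\{\tau\beta>\hat\beta\}$ controls the
last term.
\end{proof}

\subsection*{Stability}

From now until the end of Section \ref{stat}, assume
$\zeta>\zeta_*(s_\infty)$. For a cell $W$ define
$$S(W)=\int_W\lambda-(\ind_W\lambda,Q\ind_W\lambda)+(\ind_Wh,P\ind_Wh).$$
Call $W$ {\bf stable} if $S(W)>-\gamma N_0$. This depends only on the
particles in $W^{(1)}$.

\begin{lemma}\label{stable}
Let $W\subseteq\Lambda$ be a cell. Given the particles outside $W$, the
probability that $W$ is not stable is at most $CN_0^{-1/2}$.
\end{lemma}

\begin{proof}
All expectations here are conditional on the particles outside $W$. Take
$f((x,i),X)=i\ind_W(x)$ in (\ref{F}). Then $F$ is the sum of the colours
in $W$ minus $\int_Wh$, and it is steady. When $x\in W$ and
$\lambda_i(x)>0$,
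$$i\,\Delta_{(x,i)}F=1+K_\sigma(\ind_W\lambda_i)(x)
-K(\ind_W\lambda_{-i})(x).$$
Multiplying by $\lambda_i$, integrating and summing gives
$$\sum_i\int_Wi\,\lambda_i(x)\,\Delta_{(x,i)}F\;\mu(dx)=S(W)=:S.$$
By (\ref{ibp}) with $g=F$ we have $\ey F^2=\ey S\leq CN_0$.

The function $S$ is also steady. So
$\Theta=\min\{1,(-S/\gamma N_0)^+\}$ satisfies
$|\Delta_\xi\Theta|\leq C/N_0$. Apply (\ref{ibp}) with $g=F\Theta$, using
$\Delta(F\Theta)=\Theta\,\Delta F+(F+\Delta F)\Delta\Theta$. This gives
$$0\leq\ey[F^2\Theta]\leq\ey[\Theta S]+C\,\ey(|F|+C)
\leq-\gamma N_0\,\py(S\leq-\gamma N_0)+C\sqrt{N_0}.\qedhere$$
\end{proof}

\subsection*{Absence of interfaces}

Call a cell $W$ {\bf accurate} if
$\int_{W^{(d)}}\mathrm{err}\leq\sqrt\eps\,N_0$. The next lemma is
deterministic.

\begin{lemma}\label{det}
For large $d$, every accurate and stable cell is good.
\end{lemma}

\begin{proof}
Let $a\in(0,1)$ be a small constant, to be chosen in Step 2. The
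constants $C,c$ will not depend on $a$. Put
$$\chi(x)=e^{-a\,\mathrm{dist}(x,W)},\qquad t=\exp(-d^{1/4}).$$
By (\ref{growth}), $\int\chi\leq2N_0$ for large $d$. Call $f$ {\bf
negligible} if $\int\chi|f|\leq e^{-c\sqrt d}N_0$, and write $f\approx g$
if $f-g$ is negligible. By accuracy and (\ref{growth}), the function
$\mathrm{err}$ is negligible. Thus
\begin{equation}\label{mf}
\alpha\approx P\rho,\quad\beta\approx Qu,\quad Ph\approx Pu,\quad
\hat\alpha\approx P\hat\rho,\quad\hat\beta\approx Q\hat u,\quad
\alpha\approx\hat\alpha .
\end{equation}
The ratios $P\chi/\chi$ and $Q\chi/\chi$ lie between $c$ and $C$. So $P$
and $Q$ preserve negligibility, and a function $g\geq0$ is negligible
whenever $Pg$ is. Also, $g$ is negligible whenever $g^2$ is, by the
Cauchy--Schwarz inequality.

\medskip\noindent{\em Step 1: the positive part of $u$ solves the
equation for $u$.}
Let $\beta_*=\max(\hat\beta,|\beta|)$, so that
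$\beta_*\approx\hat\beta$. Put
$$g=2\zeta e^{-\alpha}(\cosh\beta_*-\cosh\beta)
\geq c(\beta_*-|\beta|)^2 .$$
By (\ref{fields}) and (\ref{mf}), $g\approx\hat\rho-\rho$ and
$Pg\approx\hat\alpha-\alpha\approx0$. Hence $g$ is negligible, and
$\hat\beta\approx|\beta|$. By (\ref{fields}) this gives
$\hat u\approx|u|$, and so $|\beta|\approx Q|u|$. Combining this with
$\beta\approx Qu$, we obtain
\begin{equation}\label{plus}
\beta^+\approx Qu^+,\qquad(-\beta)^+\approx Q(-u)^+ .
\end{equation}

\medskip\noindent{\em Step 2: $u$ is rarely of order $t$.}
Define
$$V=u^++t^2,\qquad\psi=\min(V/t,\,t/V)^a,\qquad w=\chi\psi,\qquad
I=\int w .$$
We claim that, if $a$ is small enough, then for large $d$
\begin{equation}\label{claim}
I\leq t^{a/4}N_0 .
\end{equation}
Suppose not, and write $\av f=I^{-1}\int wf$. Let
$E=\{t^{3/2}\leq u\leq t^{1/2}\}$. Outside $E$ we have
$\psi\leq2t^{a/2}$, so $\av{\ind_{E^c}}=o(1)$. If $f$ is negligible then
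$\av{|f|}=o(t^2)$.

By (\ref{plus}), $QV\approx\beta^++qt^2$. The ratio $(\beta^++qt^2)/V$ is
at most $C$ everywhere. On $E$ we have $0<\beta\leq Ct^{1/2}$, so by
(\ref{fields}) the ratio equals $1/\rho+o(1)$ there. Therefore
\begin{equation}\label{one}
\av{QV/V}=\av{1/\rho}+o(1)\leq C .
\end{equation}
We shall bound the left side from below and $\av{1/\rho}$ from above.

Consider $x,y$ with $|x-y|<1$ and $V(x)\leq V(y)$. Put $g=w/V$. Since
$\psi/V$ is a decreasing function of $V$, we have
$g(x)\geq e^{-a}g(y)$. By symmetry of the kernel,
$$\int w\Big(\frac{QV}V-q\Big)
=\iint_{V(x)<V(y)}Q(x,y)\,\big(g(x)-g(y)\big)\big(V(y)-V(x)\big).$$
The product of the last two factors is at least $-aw(y)$. Hence
\begin{equation}\label{two}
\av{QV/V}\geq q(1-a).
\end{equation}

For the same $x,y$, put $R=eV(y)/V(x)$. Then $w(y)/w(x)$ lies between
$R^{-a}$ and $R^a$, so $|w(x)-w(y)|\leq(R^a-1)w(x)\leq aRw(x)$. By
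(\ref{one}) we get $\mathcal E_Q(w;\R^d)\leq CaI$. Lemma \ref{poin} then
gives $\mathcal E_P(w;\R^d)\leq CaI$.

Now let $f=\rho-\rho_0$. Symmetry of the kernel gives
$$\int wfPf=(f\sqrt w,Pf\sqrt w)
+\frac12\iint P(x,y)f(x)f(y)\Big(\sqrt{w(x)}-\sqrt{w(y)}\Big)^2 .$$
The square is at most $|w(x)-w(y)|$. Using Lemma \ref{gauss} for the
first term, we find that $\av{fPf}\geq-Ca-o(1)$.

On the other hand, (\ref{fields}), (\ref{mf}) and the definition of
$\rho_0$ give
$$\log(\rho/\rho_0)\approx-Pf+\log\cosh\beta .$$
The last term is bounded, and is $o(1)$ on $E$. Multiply by $f$ and
average. Since $f\log(\rho/\rho_0)\geq f^2/(2\zeta)$, we obtain
$\av{f^2}\leq Ca+o(1)$. Together with (\ref{one}) and (\ref{two}), this
yields
$$q(1-a)\leq\av{1/\rho}+o(1)\leq1/\rho_0+C\sqrt a+o(1).$$
For small $a$ this contradicts (\ref{gamma}). So (\ref{claim}) holds.

\medskip\noindent{\em Step 3: the set $H=\{u>t\}$ nearly fills $W$ or
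nearly misses it.}
Outside $H$ we have $\beta^+\leq Cu^+\leq Ct\psi$. Everywhere we have
$tQ\ind_H\leq Qu^+\approx\beta^+$. Hence, by (\ref{claim}),
$$\int_{H^c}\chi\,Q\ind_H\leq CI+t^{-1}e^{-c\sqrt d}N_0
\leq Ct^{a/4}N_0 .$$
Since $\chi\geq e^{-3}$ on $W^{(3)}$, it follows that
$\mathcal E_Q(\ind_H;W^{(2)})\leq Ct^{a/4}N_0$. By Lemma \ref{poin}, the
fraction $\theta$ of $W$ occupied by $H$ satisfies
$$\theta(1-\theta)\leq Cd^4t^{a/4}=o(1).$$
Steps 2 and 3 apply equally to $-u$, so the same is true of $\{u<-t\}$.

\medskip\noindent{\em Step 4: conclusion.}
Let a bar denote an average over $W$. The points within distance $1$ of
$\partial W$ have measure $o(N_0)$. So for bounded $f$ we have
$\overline{Pf}=p\bar f+o(1)$ and $\overline{Qf}=q\bar f+o(1)$. By
(\ref{mf}), it follows that $\bar\lambda=\bar\rho+o(1)$ and
$\bar h=\bar u+o(1)$. Jensen's inequality gives
$$\bar\rho\geq2\zeta e^{-\bar\alpha}=2\zeta e^{-p\bar\rho}+o(1),$$
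and therefore $\bar\lambda\geq\rho_0-o(1)$.

Write $\ind_W\lambda$ as $\bar\lambda\ind_W$ plus a function with
integral zero, and apply Lemma \ref{gauss} to the latter. This gives
$(\ind_W\lambda,Q\ind_W\lambda)\geq(q\bar\lambda^2-o(1))N_0$. Since
$Ph\approx Pu$ and $|h|\leq\zeta$, we also have
$(\ind_Wh,P\ind_Wh)\leq(\zeta\overline{|u|}+o(1))N_0$. The function
$y-qy^2$ decreases for $y\geq1/(2q)$. So stability and (\ref{gamma})
imply
$$-\gamma<S(W)/N_0\leq-3\gamma+\zeta\overline{|u|}+o(1).$$

Thus $\overline{|u|}\geq2\gamma/\zeta-o(1)$. For some sign $\tau$, the
set $\{\tau u>t\}$ then occupies a fraction at least $c$ of $W$. By Step
3 the fraction is $1-o(1)$. Consequently
$\tau\bar h=\overline{|u|}+o(1)\geq\gamma/\zeta$, and $W$ is good with
colour $\tau$.
\end{proof}

\subsection*{Proof of Theorem \ref{cells}}

\begin{proof}
Assume that $T$ is non-empty. Choose $n\geq|T|/9$ members of $T$ that are
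congruent modulo $3$. Their cells are at distance at least $\ell$ from
each other. Let $D$ be the union of the $d$-neighbourhoods of these
cells. By (\ref{growth}), $nN_0\leq N\leq8nN_0$.

On the event of Lemma \ref{recolour}, at most $C\sqrt\eps\,n<n/2$ of the
$n$ cells fail to be accurate. By Lemma \ref{stable}, applied to one cell
at a time, the probability that more than $n/2$ of them are unstable is
at most $2^n(CN_0^{-1/2})^{n/2}$. Outside these two exceptional events,
some cell is both accurate and stable, and it is good by Lemma \ref{det}.
Since $N_0\geq d^{2d}$, the exceptional probability is at most
$$e^{-\eps^7nN_0}+\big(Cd^{-d/2}\big)^n\leq e^{-dn}.\qedhere$$
\end{proof}

\paragraph{Remark -- the role of the plane.}
A cube of the full lattice $\ell\Z^d$ overlaps $3^d-1$ others. Working
with that lattice would replace the $9$ in Theorem \ref{cells} by $3^d$,
and the resulting bound would be useless. The planar arrangement of
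\cite{chr} keeps the number of neighbours fixed while the failure
probability of a cell tends to zero.

\section{Stationarization}\label{stat}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Sample from $\py_{B(0,k)}$, and translate by an independent uniform point
of $B(0,k)$. On any bounded set $D$, the resulting law has density at
most $e^{2\zeta\mu(D)}$ with respect to the Poisson process. By weak
compactness and a diagonal argument, there is a subsequence of values of
$k$ along which the probabilities of all local events converge. Call the
limit $\nu$.

Any fixed bounded set lies in the translated ball with probability
tending to $1$, and the interaction has finite range. Hence $\nu$ is a
Gibbs measure. It is invariant under translations, permutations of the
coordinates, and reversal of the colours. (This construction works at
every activity.) Since goodness is local, the bound of Theorem
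\ref{cells} holds under $\nu$.

Call $v\in\Z^2$ bad if $W(v)$ is not good, and put $\delta=e^{-d/9}$. We
apply the Peierls argument (see \cite{grim}). There is almost surely no
infinite path of bad sites, even if diagonal steps are allowed. So if two
given sites are not joined by a nearest-neighbour path of good sites,
then one of them is bad or is surrounded by a circuit of bad sites,
possibly with diagonal steps. This has probability at most
$$2\delta+2\sum_{n\geq4}n8^n\delta^n\leq C\delta .$$
Cells joined by a good path have the same colour.

Any $x\in\ell\Z^d$ can be reached from $0$ by changing one coordinate at
a time, and each change takes place within a translate of a coordinate
plane. Hence, with probability at least $1-Cd\delta=1-o(1)$, the cubes
$W(0)$ and $x+W(0)$ are good with the same colour. Let $h_x$ be the
average of $h$ over $x+W(0)$, and put $\gamma_0=\gamma/\zeta$. Since
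$|h_x|\leq\zeta$, for large $d$ we get
\begin{equation}\label{lro}
\ey_\nu[h_0h_x]\geq\gamma_0^2/2\qquad\text{for all }x\in\ell\Z^d .
\end{equation}

By the ergodic theorem, the average of $h$ over $[-k,k]^d$ converges
almost surely to a limit $h_\infty$. This is also the limit of the
averages of $h_x$ over $\ell\Z^d\cap[-k,k]^d$. So (\ref{lro}) gives
$\ey_\nu h_\infty^2\geq\gamma_0^2/2$. By colour symmetry, the event
$\{h_\infty\geq\gamma_0/2\}$ has positive probability.

This event is translation-invariant and belongs to the tail
$\sigma$-field. Conditioning $\nu$ on it therefore gives an invariant
Gibbs measure. The magnetization of that measure is
$\ey h(0)=\ey h_\infty\geq\gamma_0/2$, and $\gamma_0$ does not depend on
$d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wrthm}]
Since $\zeta_*(0)=e$, Theorem \ref{main}(i) gives
$\limsup\zeta_c(d)\leq e$.

For the lower bound we use the following consequence of
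\cite[Theorem 1]{mp}. Take a complete separable metric space with a
locally finite measure. Suppose that, for each point, the image of the
measure under the distance to that point is absolutely continuous. Let
$\varphi\geq0$ be a pair potential with
$C_\varphi:=\sup_\xi\int(1-e^{-\varphi(\xi,\xi')})\,d\xi'<\infty$. Then
the Gibbs measure is unique at every activity less than $e/C_\varphi$.

Apply this to $\R^d\times\{+1,-1\}$, with the measure $\mu$ on each copy
of $\R^d$ and the metric $|x-y|+\ind[i\neq j]$. Let $\varphi$ be infinite
on conflicting pairs and zero otherwise. Then $C_\varphi=1+\sigma^d$, so
$\zeta_c(d)\geq e/(1+\sigma^d)\to e$.
\end{proof}

\section{Low Activity}\label{low}

To prove Theorem \ref{main}(ii) we compute the pressure. Let
$$Z_R(\zeta)=\sum_{n\geq0}\frac{\zeta^n}{n!}\sum_{i_1,\dots,i_n}
\mu^n\big\{x\in B(0,R)^n:\text{no two of the }(x_j,i_j)
\text{ conflict}\big\}.$$
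The pressure $\pi(\zeta)=\lim_{R\to\infty}R^{-d}\log Z_R(\zeta)$ exists,
is convex in $\log\zeta$, and lies in $[0,2\zeta]$; see \cite{book}. Its
second virial approximation is $\pi_0(\zeta)=\rho_0+p\rho_0^2/2$. A
direct calculation gives $d\pi_0/d\log\zeta=\rho_0$.

\begin{lemma}\label{dens}
Let an invariant Gibbs measure with activity $\zeta$ have total density
$\varrho$. Then
\begin{gather}
\theta\varrho\leq\pi(\zeta e^\theta)-\pi(\zeta)
\quad\text{for all }\theta\in\R,\label{tangent}\\
\log\varrho+p\varrho\geq\log2\zeta+\ey\log\cosh\beta(0)-o(1),
\label{jensen}
\end{gather}
where the $o(1)$ is uniform over such measures.
\end{lemma}

\begin{lemma}\label{press}
If $\zeta<\zeta_*(s_\infty)$ then $\pi(\zeta)\leq\pi_0(\zeta)+o(1)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{dens}]
Let $Y$ be the number of centres in $B(0,R)$. With any boundary
condition, the partition function of $B(0,R)$ lies between $Z_{R-1}$ and
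$Z_R$. Hence $\ey e^{\theta Y}\leq Z_R(\zeta e^\theta)/Z_{R-1}(\zeta)$.
Jensen's inequality and the limit $R\to\infty$ give (\ref{tangent}).

By (\ref{gnz}), $\ey\lambda(0)=\varrho$ and $\ey\alpha(0)=p\varrho$. By
Lemma \ref{regular} and invariance, $\ey\rho(0)=\varrho+o(1)$. Now
(\ref{jensen}) follows from (\ref{fields}) and the inequality
$\log\ey\rho(0)\geq\ey\log\rho(0)$. (Jensen's inequality is used in a
similar way for one-component hard spheres in \cite{jjp}.)
\end{proof}

\begin{proof}[Proof of Lemma \ref{press}]
Work under $\py_\Lambda$ with $\Lambda=B(0,R)$. Having defined the
fields, set them all to zero outside $\Lambda$. Write $\simeq$ between
two quantities if their expectations differ by at most $o(1)R^d$ for all
$R$ that are sufficiently large in terms of $d$. Boundary effects are of
smaller order than this.

We start from the virial identity. Rescale the centres in $Z_R$ by $1/R$.
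The $n$th term acquires a factor $R^{dn}$, and the exclusion distances
become $1/R$ and $\sigma/R$. Differentiating the factor counts particles.
Differentiating the constraints gives an integral over pairs of particles
in contact. Thus, for almost every $R$,
\begin{equation}\label{virial}
\frac{d\log Z_R}{d\log R^d}=\ey\bigg[\int\lambda
+\frac12\sum_i\big(\lambda_i,\;sS_\sigma\lambda_i+S_1\lambda_{-i}\big)
\bigg].
\end{equation}
By Lemma \ref{gauss}, the sum is $\simeq U:=(\lambda,P\lambda)-(h,Qh)$.

Apply Lemma \ref{regular} with $D=B(0,R-2)$. It gives
$\int\lambda\simeq\int\rho$, together with two expressions for $U$:
\begin{align*}
U&\simeq(\rho,\alpha)-(u,\beta)=-\sum_i\int m_i\log(m_i/\zeta),\\
U&\simeq(\rho,P\rho)-(u,Qu)\simeq p\|J\rho\|_2^2-q\|Ju\|_2^2 .
\end{align*}
The last step uses Lemma \ref{gauss} again. Write $U/2=U-U/2$, and use
the first expression for $U$ and the second for $U/2$. With
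$\eta(y)=y-y\log(y/\zeta)$, the right side of (\ref{virial}) is then
$$\simeq\sum_i\int\eta(m_i)-\frac p2\|J\rho\|_2^2+\frac q2\|Ju\|_2^2 .$$
Since $\eta$ is concave, $\int\eta(m_i)\leq\int\eta(Jm_i)$. So this
expression is at most $\int\Phi(Jm_+,Jm_-)$, where
$$\Phi(y,z)=\eta(y)+\eta(z)-\frac p2(y+z)^2+\frac q2(y-z)^2 .$$
We have $\Phi(y,z)\leq C(\sqrt y+\sqrt z)$, and $Jm_i$ has Gaussian decay
outside $\Lambda$. Hence the complement of $\Lambda$ contributes at most
$o(R^d)$ as $R\to\infty$. Integrating (\ref{virial}) over $R$ yields
$\pi\leq\max\Phi+o(1)$.

It remains to maximize $\Phi$. The maximum is attained at a critical
point with $y,z>0$. Put $r=y+z$ and $b=q(y-z)$. The critical point
equations are
$$r=2\zeta e^{-pr}\cosh b,\qquad b=qr\tanh b .$$
Suppose that $b\neq0$. Then $qr=b\coth b$, and so
$$\log2\zeta=\log\frac1q-\log\frac{\sinh b}b+\frac pq\,b\coth b .$$
The function $\log(\sinh b/b)$ is convex and vanishes at $0$. It is
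therefore at most $b$ times its derivative, that is, at most
$b\coth b-1$. As $p\geq q$, we get
$\log2\zeta\geq\log(1/q)+p/q=\log2\zeta_*(s)$, which is false for large
$d$. So $b=0$ and $r=\rho_0$, and this gives $\max\Phi=\pi_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
An invariant Gibbs measure exists at every activity $\zeta'$. By
(\ref{tangent}), its total density equals $d\pi/d\log\zeta'$ wherever
that derivative exists. By (\ref{jensen}), the density is at least
$\rho_0(\zeta')-o(1)$. Integrating over $\zeta'\in(0,\zeta)$ and using
Fatou's lemma gives $\pi(\zeta)\geq\pi_0(\zeta)-o(1)$.

Take $\theta>0$ with $\zeta e^\theta<\zeta_*(s_\infty)$. By
(\ref{tangent}) and Lemma \ref{press}, every invariant Gibbs measure with
activity $\zeta$ satisfies
$$\varrho\leq\frac{\pi_0(\zeta e^\theta)-\pi_0(\zeta)}\theta+o(1)
\leq\rho_0(\zeta e^\theta)+o(1).$$
Since $\theta$ may be arbitrarily small, $\varrho\leq\rho_0(\zeta)+o(1)$.
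Now (\ref{jensen}) forces $\ey\log\cosh\beta(0)=o(1)$. The magnetization
equals $\ey\beta(0)/q$, so it is $o(1)$, uniformly over the invariant
Gibbs measures.
\end{proof}

\section*{Open Problems}

\begin{enumerate}
\item[(i)] Does the mixture demix for every $\sigma<1$ in a fixed
dimension, such as $d=3$?
\item[(ii)] Let $s_\infty>0$ and $\zeta<\zeta_*(s_\infty)$. Is
$M_d(\zeta)$ exactly zero for all large $d$?
\item[(iii)] For the Widom--Rowlinson model, given $\delta>0$ and $d$
large, does demixing hold simultaneously for all $\zeta\geq e+\delta$?
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{akn} M. Aizenman, H. Kesten and C. M. Newman. Uniqueness of the
infinite cluster and continuity of connectivity functions for short and
long range percolation. {\em Comm. Math. Phys.} 111 (1987), 505--531.

\bibitem{bm} A. Basak and S. Mukherjee. Universality of the mean-field
for the Potts model. {\em Probab. Theory Related Fields} 168 (2017),
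557--600.

\bibitem{cfp} H.-O. Carmesin, H. L. Frisch and J. K. Percus. Binary
nonadditive hard-sphere mixtures at high dimension. {\em J. Stat. Phys.}
63 (1991), 791--795.

\bibitem{chat} S. Chatterjee. Stein's method for concentration
inequalities. {\em Probab. Theory Related Fields} 138 (2007), 305--321.

\bibitem{cck} J. T. Chayes, L. Chayes and R. Koteck\'y. The analysis of
the Widom--Rowlinson model by stochastic geometric methods. {\em Comm.
Math. Phys.} 172 (1995), 551--569.

\bibitem{chen} L. H. Y. Chen. Poisson approximation for dependent trials.
{\em Ann. Probab.} 3 (1975), 534--545.

\bibitem{chr} C. Cotar, A. E. Holroyd and D. Revelle. A percolating hard
sphere model. {\em Random Structures Algorithms} 34 (2009), 285--299.

\bibitem{der} D. Dereudre. Introduction to the theory of Gibbs point
processes. In {\em Stochastic Geometry}, Lecture Notes in Math. 2237,
181--229. Springer, 2019.

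\bibitem{gh} H.-O. Georgii and O. H\"aggstr\"om. Phase transition in
continuum Potts models. {\em Comm. Math. Phys.} 181 (1996), 507--528.

\bibitem{grim} G. Grimmett. {\em Percolation}, second edition. Springer,
1999.

\bibitem{hp} D. Hadas and R. Peled. On the critical fugacity of the
hard-core model on regular bipartite graphs. arXiv:2603.27144.

\bibitem{jjp} M. Jenssen, F. Joos and W. Perkins. On the hard sphere
model and sphere packings in high dimensions. {\em Forum Math. Sigma} 7
(2019), e1.

\bibitem{ll} J. L. Lebowitz and E. H. Lieb. Phase transition in a
continuum classical system with finite interactions. {\em Phys. Lett. A}
39 (1972), 98--100.

\bibitem{mp} M. Michelen and W. Perkins. Potential-weighted connective
constants and uniqueness of Gibbs measures. arXiv:2109.01094.

\bibitem{penrose} M. D. Penrose. Continuum percolation and Euclidean
minimal spanning trees in high dimensions. {\em Ann. Appl. Probab.} 6
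(1996), 528--544.

\bibitem{book} D. Ruelle. {\em Statistical Mechanics: Rigorous Results}.
Benjamin, 1969.

\bibitem{ruelle} D. Ruelle. Existence of a phase transition in a
continuous classical system. {\em Phys. Rev. Lett.} 27 (1971),
1040--1041.

\bibitem{sl} A. Santos and M. L\'opez de Haro. Demixing can occur in
binary hard-sphere mixtures with negative nonadditivity. {\em Phys. Rev.
E} 72 (2005), 010501.

\bibitem{wr} B. Widom and J. S. Rowlinson. New model for the study of
liquid--vapor phase transitions. {\em J. Chem. Phys.} 52 (1970),
1670--1684.

\end{thebibliography}

\end{document}
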